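\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\Disc}{\mathbb{D}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Failure of Conformal Invariance for the Critical Invasion Percolation Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Invasion percolation trees are built from critical percolation clusters, yet simulations suggest that they are neither conformally invariant nor described by the Schramm--Loewner Evolution (SLE). This study gives proofs. For nontrapping site invasion on the square lattice, we consider three explorations of the tree: the invasion order, Breadth--First Search and right--first Depth--First Search. The rescaled Loewner driving functions of the first two have no limit, not even a discontinuous one. That of the third cannot converge to a Brownian motion, whatever the diffusion coefficient and the drift. We then show that the invaded cluster itself is not conformally invariant, so that no other exploration order can restore the symmetry. Finally, we treat the minimal spanning tree obtained by running the invasion to completion, with bond labels on the square lattice or site labels on the triangular lattice. Its branches approach a boundary point with an exponent strictly larger than one, which conformal invariance forbids. This proves, in domains with free boundary, the conformal non-invariance conjectured for this tree by Garban, Pete and Schramm.
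\end{abstract}

\section{Introduction}\label{sec:intro}

Invasion percolation describes the slow displacement of one fluid by another in a porous medium~\cite{WW}. The invading fluid always enters the accessible pore of least resistance, and the cluster becomes critical without the tuning of any parameter. Recording how each pore was entered turns the cluster into a tree. When the resistances sit on the bonds and the whole sample is invaded, this tree is the minimal spanning tree (MST).

In two dimensions, many critical models are invariant under conformal maps in the scaling limit. Their curves are then described by the Schramm--Loewner Evolution (SLE), in which the driving function of Loewner's equation is a Brownian motion with diffusion coefficient $\kappa$~\cite{Schramm}. Examples include critical percolation on the triangular lattice~\cite{Smirnov} and the uniform spanning tree~\cite{LSW}.

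A tree has a driving function only after an order of exploration has been chosen, as in the exploration trees of Sheffield~\cite{Sheffield}. Abril, Moreira, Andrade and Herrmann~\cite{Abril} simulated nontrapping invasion percolation (NTIP) in the half--plane and compared three orders: the invasion itself, Depth--First Search (DFS) and Breadth--First Search (BFS). The NTIP and BFS spectra did not look Brownian. The DFS driving function resembled a Brownian motion with a drift, but four estimates of $\kappa$ ranged from $2.85$ to $7.12$. They took this as evidence against conformal invariance of the three explorations.

The corresponding question for the trees themselves is older. Subsequential scaling limits of the MST were constructed in~\cite{ABNW}. Wilson~\cite{Wilson} found numerically that the meeting point of the branches joining three boundary points is not conformally invariant. On the other hand, watersheds, which are closely related to MST branches, passed numerical tests for SLE~\cite{Daryaei}. Garban, Pete and Schramm~\cite{GPS} proved that on the triangular lattice the MST and the invasion tree have scaling limits invariant under rotations and dilations, and conjectured that neither is conformally invariant. Their report~\cite{Pete} calls this the main remaining open problem for the MST, and suggests that invasion percolation may be the easier case. It is known that near-critical interfaces are singular with respect to critical ones~\cite{NW}, and that invasion clusters differ from critical clusters~\cite{DSV}. We are not aware of a proof of non-invariance for either tree, in any domain.

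Here we prove three results. The first establishes the conclusion of~\cite{Abril} for their model and all three orders, and excludes for two of the orders even driving functions with jumps, such as L\'evy processes. The second shows that the invaded cluster of the same model is not conformally invariant. The third shows that conformal invariance fails already for a single branch of the MST in a domain with free boundary, which is the setting of Wilson's test. The last two results do not depend on any exploration order. No proof assumes that a scaling limit exists or that critical percolation is conformally invariant.

In Sec.~\ref{sec:methods} we define the trees and their driving functions, and state the percolation estimates that we use. Section~\ref{sec:results} contains the three theorems and their proofs. Section~\ref{sec:conclusions} summarizes them and lists what remains open.

\section{Methods}\label{sec:methods}

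This section introduces the models, the explorations and the tools. The letters $c,C$ denote positive constants that may change from line to line, and $\Disc(z,r)$ is the closed disc of center $z$ and radius $r$. We omit integer parts.

\subsection{Creating the tree}\label{subsec:tree}

We work in the box $\Lambda_L=\{x+iy: x,y\in\mathbb Z,\ |x|\le L,\ 1\le y\le L\}$ of the upper half--plane $\Hp$. The root is the site $i$, joined to $0$ by a segment. Each site $v$ has an independent label $w(v)$, uniform on $[0,1]$. A site is accessible if it is not invaded but has an invaded neighbor. At each step the accessible site of smallest label is invaded and is joined by a bond to an invaded neighbor. Our results hold for every rule of choosing this neighbor. The process stops on reaching the sides or the top of $\Lambda_L$. We call this the \emph{site model}; it is the model of~\cite{Abril}.

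The NTIP exploration visits the sites in the order of their invasion. The other two orders are the following.

\medskip\noindent\textit{Depth--First Search (DFS):} At each branching, the subtrees are explored completely, one after another, starting with the one furthest to the right as seen from the direction of arrival.

\medskip\noindent\textit{Breadth--First Search (BFS):} Sites are visited by increasing depth, that is, distance from the root along the tree. Ties may be broken in any way.

\medskip\noindent\textit{Spanning trees:} Section~\ref{subsec:branch} concerns two variants, in which the invasion always adds the smallest bond leading to a new site and continues until the rectangle is full. In the \emph{bond model} the labels are on the bonds of $\Lambda_L$. In the \emph{triangular model} of~\cite{GPS} they are on the sites of a triangular lattice with horizontal rows, filling the same rectangle. Bonds are then ordered by the larger label of their endpoints, and next by the smaller. In both cases the result is the MST with free boundary conditions. Kruskal's construction gives its minimax property:
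\begin{itemize}
\item[(M)] If two sites are joined by a lattice path with all labels at most $q$, then the tree path between them also has all labels at most $q$.
\end{itemize}

\subsection{The SLE theory}\label{subsec:sle}

Draw the bonds continuously, from parent to child, in the chosen order. Let $K_t$ be the part drawn by time $t$, and let $g_t$ map $\Hp\setminus K_t$ conformally onto $\Hp$. Time is normalized so that $g_t(z)=z+2t/z+O(|z|^{-2})$ at infinity. Then
\begin{equation}\label{eq:loewner}
\partial_t g_t(z)=\frac{2}{g_t(z)-U_t},\qquad g_0(z)=z,
\end{equation}
where the driving function $U_t$ is the image of the growing tip. It is piecewise continuous, and we keep it constant after the exploration ends. By the value of $U$ at a site we mean its left limit at the moment when the site is reached.

A hull contained in $\Disc(0,R)$ has $t\le R^2/2$, and $K_t$ has height at most $2\sqrt t$~\cite{Lawler}. SLE$_\kappa$ is the case $U_t=\sqrt\kappa B_t$, with $B$ a standard Brownian motion. Its hulls are generated by a continuous curve~\cite{RS,LSW}. The following lemma converts geometry into bounds on $U$.

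\begin{lemma}\label{lem:access}
Suppose that the tip at time $t$ is joined to the real axis by a simple curve in $\Disc(x,r)$, $x\in\mathbb R$, which meets $K_t$ only at the tip. If the curve ends on the positive axis, then $U_t\ge x-2r$. If it ends on the negative axis, then $U_t\le x+2r$.
\end{lemma}

\begin{proof}
Consider the first case. A planar Brownian motion started at $iy$ leaves $\Hp\setminus K_t$ to the right of the tip with probability $\frac12-U_t/(\pi y)+o(1/y)$ as $y\to\infty$. To do so it must hit the curve, or the real axis to the right of the curve. Hence it must hit $\Disc(x,r)\cup[x+r,\infty)$ before $(-\infty,x-r)$. The map $z\mapsto z+r^2/(z-x)$ shows that this has probability $\frac12-(x-2r)/(\pi y)+o(1/y)$. The second case is symmetric.
\end{proof}

\subsection{Percolation estimates}\label{subsec:perc}

A site or bond is \emph{$p$-open} if its label is at most $p$, and \emph{$p$-closed} otherwise. Open paths are lattice paths. Closed paths may take diagonal steps in the site model, run on the dual lattice in the bond model, and are lattice paths in the triangular model. We repeatedly use the following consequence of the invasion rule:
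\begin{itemize}
\item[(I)] Once the invasion meets a $p$-open cluster, it takes only $p$-open sites until that cluster is entirely invaded or the process stops.
\end{itemize}

Let $A(r,R)=\{z\in\Hp: r\le\|z\|_\infty\le R\}$. A \emph{crossing} of this half--annulus joins its inner and outer boundaries. An \emph{arch} in it joins the bottom row on the left to the bottom row on the right. For large $m$, let $p_m^-<p_c<p_m^+$ be the levels at which the characteristic length of percolation is of order $m$. Comparing invasion with percolation at these levels is a standard method~\cite{Jarai,DSV}. In all three models the following hold~\cite{KestenBook,Kesten,Nolin}.
\begin{itemize}
\item[(P1)] For each $\lambda\ge1$ there is $c_\lambda>0$ such that, for $p\in[p_m^-,p_m^+]$, a rectangle of aspect ratio at most $\lambda$ and sides at most $\lambda m$ is crossed lengthwise by a $p$-open path with probability at least $c_\lambda$. The same holds for $p$-closed paths.
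\item[(P2)] The probability that a $p_m^+$-closed path leads from a given box of side $m$ to distance $km$ is at most $Ce^{-ck}$. The same holds for $p_m^-$-open paths.
\end{itemize}
We combine crossings of the same type by Harris' inequality without further comment. In the bond and triangular models, $p_c=1/2$ and $p_m^-=1-p_m^+$, and we use two more facts.
\begin{itemize}
\item[(P3)] Given the ratio $R/r$ and $\eta>0$, there is $\delta>0$ with the following property. If $R\le\delta m$ and $r$ is large, the probability of a $p$-open crossing of $A(r,R)$ varies by at most $\eta$ over $p\in[p_m^-,p_m^+]$. The same holds for $p$-closed crossings.
\item[(P4)] At $p=1/2$, the probability that $A(r,R)$ has both an open and a closed crossing is at most $Cr/R$.
\end{itemize}
Fact (P3) is Kesten's stability below the characteristic length~\cite{Kesten}; see~\cite[Theorem~1.4]{DCM} for a formulation for general shapes. Indeed, if $\pi_4$ is the four-arm probability, the derivative in $p$ is $O(R^2\pi_4(R))$, the window has width $O(1/(m^2\pi_4(m)))$, and $R^2\pi_4(R)\le C(R/m)^c\,m^2\pi_4(m)$. Fact (P4) is the universal half--plane two-arm exponent~\cite{Nolin}.

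\section{Results and Discussion}\label{sec:results}

The results come in three parts. We first treat the driving functions of the site model. We then apply a conformal map to the cluster of the same model. Finally, we test a single branch of the spanning tree at the boundary.

\subsection{Statistics of driving functions}\label{subsec:driving}

Let $n_k\le L_k$ be any sequences with $n_k\to\infty$, and let $T>0$. For the site model in $\Lambda_{L_k}$, put
\begin{equation}
W^k_t=n_k^{-1}\,U_{n_k^2t},\qquad 0\le t\le T.
\end{equation}
Convergence refers to the Skorokhod topology. For continuous limits this is uniform convergence.

\begin{theorem}\label{thm:driving}
\emph{(a)} For the NTIP and BFS explorations, $W^k$ does not converge in law to any process.
\emph{(b)} For the DFS exploration, $W^k$ does not converge in law to $\sqrt\kappa B_t+\mu t$ for any $\kappa\ge0$ and $\mu\in\mathbb R$.
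\end{theorem}

Since the sequences are arbitrary, subsequential limits are covered as well. For (a) it suffices to prove the following statement.
\begin{itemize}
\item[$(*)$] There are $c,M>0$ such that, for every $N$, all large $n$ and $L\ge Mn$, with probability at least $c$ the function $U$ makes $N$ oscillations of size at least $n/5$ before time $2n^2$.
\end{itemize}
Indeed, take $n=an_k$ with $a\le1/M$ and $2a^2\le T$. On a compact subset of Skorokhod space the number of oscillations of size $a/5$ is bounded, so $(*)$ contradicts tightness.

\medskip\noindent\textit{The NTIP exploration:} We prove $(*)$ with $M=2$. Fix a large $\lambda$ and put $q_*=p_c+\lambda/n$. We first show that a $q_*$-closed arch in $A(1.15n,1.2n)$ has probability at least a constant independent of $\lambda$, for large $n$. We use an entropy bound of the kind found in~\cite{DM}.

The existence of the arch is decided by revealing the open clusters attached to the inner boundary, together with their neighbors. At $p_c$ this reveals $o(n^2)$ sites on average, by (P1). The relative entropy of the revealed data at level $p_c$ with respect to level $q_*$ is therefore $o(n^2)\cdot O(\lambda^2/n^2)=o(1)$. By Pinsker's inequality the probability of the arch differs by $o(1)$ from its value at $p_c$, as required.

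By independence, with probability at least $c$ this closed arch exists together with a $p_c$-open arch $\Gamma$ in $A(n,1.1n)$. Choose $\Gamma$ as a function of the set of $p_c$-open sites. For $q\ge p_c$ let $\Cl_q$ be its $q$-open cluster. In each row $1\le y\le n/10$, mark the site just to the right of the rightmost site of $\Cl_q$, and the site just to the left of the leftmost one.

Given all labels that are at most $q$, the other labels are independent and uniform on $(q,1]$. Hence the levels at which a currently marked site opens, on the right and on the left, form two independent Poisson processes of intensity $(n/10)\,dq/(1-q)$. If $\Cl_q$ leaves the box $\|z\|_\infty\le1.2n$, continue both processes independently; this does not happen before $q_*$ when the closed arch exists. Each process has at least $\lambda/11$ points on average in $[p_c,q_*]$. For $\lambda$ large, they alternate at least $N$ times except with probability $c/2$.

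Suppose that both arches exist, and let $v$ be a marked site that opens at level $q\le q_*$. Write $\Cl_{q-}$ for the cluster just below level $q$. The invasion meets $\Gamma$ before $v$. By (I), it then takes all of $\Cl_{q-}$, then $v$, and no label larger than $q$ in between. So when $v$ is invaded, every earlier site either belongs to $\Cl_{q-}$ or is enclosed by $\Gamma$. In particular, marked sites are invaded in the order in which they open. This happens before the closed arch is passed, hence before time $2n^2$.

If $v$ is marked on the right, its row is still empty to the right of $v$. Follow this row to $\Re z=1.2n+1$ and then go down to the axis. This curve lies in $\Disc(1.1n,0.2n)$, so Lemma~\ref{lem:access} gives $U\ge0.7n$ at $v$. At sites marked on the left, $U\le-0.7n$. This proves $(*)$ for NTIP.

\medskip
For the other two orders we need a fork in the tree.

\begin{lemma}\label{lem:fork}
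There are $c,M>0$ such that the following holds for large $n$, $h=n/100$ and $L\ge Mn$. There is an event $E$, determined by the labels, with $\Pb(E)\ge c$, on which:
\begin{itemize}
\item[\emph{(i)}] every tree path from the root has height at most $3h$ until it meets $|\Re z|=n$;
\item[\emph{(ii)}] a tree path $\pi_+$ joins the root to $\Re z=n$ inside $[-7h,n]\times[1,3h]$, and a tree path $\pi_-$ joins the root to $\Re z=-n$ inside $[-n,7h]\times[1,3h]$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $F$ be the event that $[-2n,2n]\times[1,h]$ has a $p_c$-open horizontal crossing and that each square $[jh,(j+1)h]\times[1,h]$, $-7\le j\le6$, has a $p_c$-open vertical crossing. Reveal the lowest horizontal crossing $\Gamma$ and the states at level $p_c$ of the sites on and below it. With probability at least $\Pb(F)\ge c$, the outcome is compatible with $F$. Fix such an outcome, and let $\Cl$ be the $p_c$-open cluster of $\Gamma$.

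The parts of the vertical crossings below $\Gamma$ have two consequences. First, every path from the root meets $\Cl$ before leaving the box $Q=[-h,h]\times[1,h]$. Second, recall that each site of a lowest crossing is in the bottom row or is joined to it by a closed path lying below the crossing~\cite{KestenBook}. For sites with $4h-1\le|\Re z|\le5h+1$, this closed path is confined to $2h\le|\Re z|\le7h$.

Put $p=p_n^+$ and require the following of the unrevealed labels:
\begin{enumerate}
\item a \emph{roof}, made of a $p$-closed horizontal crossing of $[-3n,1.1n]\times[2h,3h]$ and a $p$-closed vertical crossing of $[-3n,-2.5n]\times[1,3h]$;
\item in each of the two columns $4h\le|\Re z|\le5h$, a $p$-closed path from height $3h$ down to a site adjacent, possibly diagonally, to $\Gamma$;
\item a $p$-open path in $\Re z\ge1.5n$ from a neighbor of $\Gamma$ to the boundary of $\Lambda_L$ (its sides or top).
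\end{enumerate}
The first two requirements have conditional probability at least $c$ by (P1). The third concerns a disjoint region and has conditional probability at least $c$ by (P1) and (P2). To obtain $E$, require also that no $p_c$-open path joins $\|z\|_\infty\le2n$ to the boundary of $\Lambda_L$. For $M$ large this removes at most half of the probability.

On $E$, the invasion meets $\Cl$ before leaving $Q$. By (I), it then takes only $p_c$-open sites until $\Cl$ is exhausted, and it cannot stop during this phase. Afterwards it takes only $p$-open sites, by requirement~3. The roof is therefore never invaded, which proves (i). Moreover, every ancestor of a site of $\Gamma$ is in $Q$ or is $p_c$-open.

Requirement~2 and the closed paths below $\Gamma$ give two barriers $S_\pm$ from the roof to the bottom row, contained in $2h\le\pm\Re z\le7h$. Each consists of $p_c$-closed sites and one site of $\Gamma$. The tree path from the root to a site of $\Gamma$ avoids the roof and can cross each barrier at most once.

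If this path ends on $\Re z=n$, it starts and ends outside the region enclosed by the roof and $S_-$, so it never enters that region. If it ends on $\Re z=-n$, it starts and ends inside the region enclosed by the roof and $S_+$, so it never leaves that region. Stopping the two paths at their first visit to $|\Re z|=n$ gives (ii).
\end{proof}

\noindent\textit{The BFS exploration:} On $E$, let $v$ be the first visited site with $|\Re v|=n$, and let $d$ be its depth. By symmetry of the conclusions of Lemma~\ref{lem:fork}, assume $\Re v=-n$. Until $v$ is reached, the hull lies in $[-n,n]\times[0,3h]$ and the time is at most $n^2$. The path $\pi_+$ has length at least $d$.

For each $j\in[d-h,d-1]$, BFS visits both the ancestor of $v$ at depth $j$ and the site of $\pi_+$ at depth $j$, before any deeper site. From each of them, follow the remainder of its path, which is not yet drawn, and then the line $\Re z=\mp n$ down to the axis. The first curve lies in $\Disc(-n,4h)$, and the second in $\Disc(n/2,0.58n)$. Lemma~\ref{lem:access} gives $U\le-0.9n$ at the first site and $U\ge-0.7n$ at the second. Thus $U$ makes at least $h-1$ oscillations of size $n/5$. This proves $(*)$ for BFS and completes the proof of Theorem~\ref{thm:driving}(a).

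\medskip\noindent\textit{The DFS exploration:} We show that, for $n$ and $L/n$ large,
\begin{equation}\label{eq:bias}
\Pb(\text{DFS reaches $\Re z=n$ before $\Re z=-n$})\ge\tfrac12+c .
\end{equation}
An \emph{exit path} is a tree path from the root, stopped at its first site with $|\Re z|=n$. A right exit path and a left exit path share an initial segment and are disjoint afterwards. By planarity, the right one turns further to the right where they separate, so DFS completes it first. The event in~\eqref{eq:bias} therefore occurs whenever a right exit path exists.

Let $Y$ be the event that the invasion reaches $|\Re z|=n$ before stopping. By (I), it occurs if there are a $p_c$-open arch in $A(2n,\sqrt{nL})$ and a $p_c$-closed arch in $A(2\sqrt{nL},L/2)$. Hence $\Pb(Y)\to1$ as $L/n\to\infty$. Let $E'$ be the union of $E$ and its mirror image. A right exit path exists if the invasion reaches the right line first. It also exists if $E'$ occurs and the invasion reaches the left line first. These events are disjoint, and by symmetry of the labels their probabilities are $\Pb(Y)/2$ and $\Pb(E')/2$. This proves~\eqref{eq:bias}.

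Now suppose that $W^k$ converges to $\sqrt\kappa B_t+\mu t$. Replace $n_k$ by $a_kn_k$, where $a_k\to0$ slowly enough. Then $L_k/n_k\to\infty$, and $W^k$ converges to $\sqrt\kappa B$ uniformly on bounded time intervals. By Skorokhod's representation we may assume that the convergence is almost sure. Let $X^k_\pm(t)$ and $X_\pm(t)$ be the suprema of $\pm\Re z$ over the rescaled hull and over the SLE hull at time $t$.

We claim that $X^k_\pm(t)\to X_\pm(t)$. If $a>X_+(t)$, the segment $\{a\}\times[0,2\sqrt t+1]$ stays away from the singularity of the limiting flow~\eqref{eq:loewner} up to time $t$. By continuous dependence, the same holds for the $k$th flow when $k$ is large. The $k$th hull is connected and has height at most $2\sqrt t$, so $X_+^k(t)\le a$. Conversely, the maps $g_t$ converge near infinity. By Carath\'eodory's kernel theorem, a quadrant $\Hp\cap\{\Re z>a\}$ that misses infinitely many of the hulls also misses the limiting hull. The argument for $X_-$ is the same.

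If $\kappa=0$, then $X_\pm\equiv0$. This is impossible, since on $E$ one of $X^k_\pm(1)$ is at least $1$.

If $\kappa>0$, let $\tau(a)$ be the first time at which the SLE curve reaches $|\Re z|=a$. It is finite by scaling. The increasing function $\tau$ has at most countably many jumps, so by scaling it is almost surely continuous at $a=1$. By reflection symmetry, with probability $1/2$ the curve is on the left line at time $\tau(1)$. In that case $X_-(t)>1>X_+(t)$ for $t$ slightly larger than $\tau(1)$, and the same inequalities hold for $X_\pm^k(t)$ when $k$ is large. So the probability in~\eqref{eq:bias} is at most $1/2+o(1)$. This contradiction proves Theorem~\ref{thm:driving}(b). \qed

\medskip
The bias in~\eqref{eq:bias} is bounded below at all scales, whereas the effect of a constant drift vanishes at small scales. This is consistent with the mean of $U_t/\sqrt t$ reported for DFS in~\cite{Abril}, which stays between $0.79$ and $1.11$ over a decade of times.

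\subsection{Conformal Mapping: Clusters with different targets}\label{subsec:cluster}

Theorem~\ref{thm:driving} leaves open whether the lack of symmetry is caused by the three orders. We now show that it is a property of the cluster.

Rescale $\Lambda_L$ by $1/L$, so that it approximates $D=(-1,1)\times(0,1)$. For a closed arc $J\subset\partial D\setminus\{0\}$, run the site model until it takes a boundary site within distance $1/L$ of $J$. Let $S_L(J)$ be the rescaled set of invaded sites. The stopping rule of Sec.~\ref{subsec:tree} corresponds to the arc $J_0$ formed by the sides and the top.

We compare laws of random compact sets in the Prokhorov distance associated with the Hausdorff metric. The cluster is \emph{conformally invariant along a sequence} $L\to\infty$ if the distance between the laws of $f(S_L(J))$ and $S_L(f(J))$ tends to zero, for all $J$ and all conformal maps $f$ of $D$ onto itself fixing $0$. This is necessary for a scaling limit to be conformally invariant.

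Let $J_\eps=[\frac12-\eps,\frac12+\eps]$ and $\zeta=\frac12+\frac i{10}$. Let $f_\eps$ be the conformal map of $D$ onto itself that fixes $0$ and sends $J_0$ to $J_\eps$.

\begin{theorem}\label{thm:cluster}
For the site model,
\begin{align}
\lim_{\eps\to0}\liminf_{L\to\infty}\Pb\big(S_L(J_\eps)\text{ meets }\Disc(\zeta,\sqrt\eps)\big)&=1,\label{eq:full}\\
\lim_{\eps\to0}\limsup_{L\to\infty}\Pb\big(f_\eps(S_L(J_0))\text{ meets }\Disc(\zeta,2\sqrt\eps)\big)&=0.\label{eq:hole}
\end{align}
Hence the cluster is not conformally invariant along any sequence.
\end{theorem}

\begin{proof}
For~\eqref{eq:full}, put $m=\eps^{3/4}L$ and $p=p_m^+$, and consider arches around the point $L/2$. By (P1), with probability tending to one there is a $p$-closed arch between the radii $2\eps L$ and $m$. By (P2) and duality, there is a $p$-open arch between the Euclidean radii $L/10$ and $L/10+\sqrt\eps L/2$, except with probability $C\eps^{-3/2}\exp(-c\eps^{-1/4})$. To reach its target, the invasion must meet the open arch and later take a site of the closed arch. By (I), it first invades the whole open arch, which passes within distance $\sqrt\eps L$ of $\zeta L$.

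For~\eqref{eq:hole}, let $z=f_\eps^{-1}(\zeta)$ and $d=\dist(z,\partial D)\le|z|$. By Koebe's theorems, the preimage of $\Disc(\zeta,2\sqrt\eps)$ lies in $\Disc(z,C\sqrt\eps\,d)$, with $C$ independent of $\eps$. Put $m=\eps^{1/4}dL$ and $p=p_m^+$.

Suppose that a $p$-closed site outside $\Disc(0,dL/2)$ is invaded. At that moment all accessible sites are $p$-closed. They contain an arch around the invaded set, of diameter at least $dL/3$. Summing (P2) over the boxes of side $m$ in which such an arch can start bounds its probability by $C\exp(-c\eps^{-1/4})$.

Apart from this event, all invaded sites outside $\Disc(0,dL/2)$ are $p$-open. By (P1), with probability tending to one a $p$-closed circuit surrounds $zL$ between the radii $C\sqrt\eps\,dL$ and $m$. This circuit lies outside $\Disc(0,dL/2)$, so it keeps the invasion away from $\Disc(zL,C\sqrt\eps\,dL)$.
\end{proof}

The mechanism is that a small target forces the invasion to a supercritical level, at which it fills the bulk. Since any complete exploration determines the cluster, none can be conformally invariant.

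\subsection{Boundary test of SLE theory}\label{subsec:branch}

The last argument uses the stopping rule. We now remove the stopping rule and consider the spanning tree of the bond or triangular model. For $a,b\in\partial D$, let $\gamma_L(a,b)\subset\overline D$ be the rescaled tree path between the sites nearest to $a$ and $b$.

The branches are \emph{conformally invariant along a sequence} if the distance between the laws of $f(\gamma_L(a,b))$ and $\gamma_L(f(a),f(b))$ tends to zero, for all $a,b\in\partial D$ and all conformal maps $f$ of $D$ onto itself. This would hold, for instance, if the branches converged to chordal SLE$_\kappa$.

\begin{theorem}\label{thm:branch}
For the bond model and the triangular model there are $\alpha,C>0$ such that, for all $\eps>0$,
\begin{equation}\label{eq:exponent}
\limsup_{L\to\infty}\Pb\big(\gamma_L(-\tfrac12,\tfrac12)\text{ meets }\Disc(0,\eps)\big)\le C\eps^{1+\alpha}.
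\end{equation}
The branches are not conformally invariant along any sequence.
\end{theorem}

We first show that~\eqref{eq:exponent} is incompatible with conformal invariance, and then prove it in three steps.

\medskip\noindent\textit{Conformal invariance forbids an exponent larger than one:} Let $\phi$ map $D$ conformally onto $\Hp$, with $\phi(0)=0$ and $\phi(\pm\frac12)=\pm1$. The branch $\gamma_L(-\frac12,\frac12)$ must cross the preimage of the imaginary axis. By~\eqref{eq:exponent} there is $y_0>0$ such that, for large $L$, it meets
\[
I=\phi^{-1}\big(\{iy:y\ge y_0\}\cup\{\infty\}\big)
\]
with probability at least $1/2$.

Fix a large $N$. Put $x_j=-1+2j/N$ and $a_j=\phi^{-1}(x_j)$ for $0\le j\le N$. In a tree, the path from $a_0$ to $a_N$ is contained in the union of the paths from $a_{j-1}$ to $a_j$. Therefore
\begin{equation}\label{eq:sum}
\frac12\le\sum_{j=1}^N\Pb\big(\gamma_L(a_{j-1},a_j)\text{ meets }I\big).
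\end{equation}
The map $\psi_j(z)=-1/(N(z-x_j)+1)$ preserves $\Hp$ and sends $x_{j-1},x_j$ to $1,-1$. Its modulus on $\phi(I)$ is at most $1/(Ny_0)$. Hence $f_j=\phi^{-1}\circ\psi_j\circ\phi$ sends $\{a_{j-1},a_j\}$ to $\{-\frac12,\frac12\}$, and sends $I$ into $\Disc(0,C/N)$.

Suppose that the branches are conformally invariant along a sequence. Applying $f_j$ and~\eqref{eq:exponent}, each term in~\eqref{eq:sum} is at most $CN^{-1-\alpha}+o(1)$ along it. This gives $1/2\le CN^{-\alpha}$, which is false for large $N$.

\medskip\noindent\textit{Step 1. Two open arms:} We return to lattice units. Let $H_p(r,R)$ be the event that $A(r,R)$ has two vertex-disjoint $p$-open crossings. By convention $H_p(r,r)$ always occurs.

\begin{lemma}\label{lem:arms}
There is $C_0\ge1$ such that, for each fixed ratio $R/r$, some $\delta>0$ satisfies
\[
\Pb(H_p(r,R))\le C_0\,r/R
\]
whenever $p=p_m^+$, $R\le\delta m$ and $r$ is large. The constant $C_0$ does not depend on the ratio.
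\end{lemma}

\begin{proof}
We may assume $R\ge8r$. We switch the color of one arm, as done at criticality in~\cite{BJ} for the triangular lattice and, using a shift, in~\cite{ReevesSosoe} for the square lattice. Condition on the $p$-open crossing $\Gamma$ closest to the positive axis. On $H_p(r,R)$ there is a second $p$-open crossing whose sites are all strictly to the left of $\Gamma$.

In the triangular model, the labels to the left of $\Gamma$ are unexplored. Replacing each such label $w$ by $1-w$ preserves their law, and turns the second crossing into a $(1-p)$-closed one.

In the bond model, let $\sigma(e)$ be the bond crossed by the translate $e+(1+i)/2$. The map $\sigma$ is injective, and $\sigma(e)$ shares an endpoint with $e$. If both endpoints of $e$ are strictly to the left of $\Gamma$, then $e$ and $\sigma(e)$ are both unexplored. Over such bonds, the families $w(e)$ and $1-w(\sigma(e))$ thus have the same conditional law. A path that is $p$-open for the second family has as its translate a $(1-p)$-closed dual path, which stays above the bottom row.

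In both models, $\Pb(H_p(r,R))$ is therefore at most the probability that $A(2r,R/2)$ has a $p$-open crossing and a $(1-p)$-closed crossing. By (P3) with $\eta=r/R$, replacing both levels by $1/2$ changes this probability by at most $2r/R$. Now apply (P4).
\end{proof}

\noindent\textit{Step 2. A branch cannot bypass a shortcut:} Two open arms give the exponent one. The gain comes from (M), in a way related to the circuit arguments of~\cite{ABNW}. Fix large integers $\lambda$ and $\ell$, to be chosen in this order. Put $r_k=8^kr$, $R=r_\ell$ and $q_k=p^-_{r_k/\lambda}$. For $0\le k<\ell$, define
\begin{align*}
O_k&=\{A(4r_k,5r_k)\text{ has a $q_k$-open arch}\},\\
V_k&=\{A(2r_k,3r_k)\text{ has a $q_k$-open crossing}\}.
\end{align*}
By (P1), $\Pb(O_k)\ge b_\lambda$ for some $b_\lambda>0$. By (P2), $\Pb(V_k)\le\eta_\lambda:=C\lambda e^{-c\lambda}$.

Suppose that a tree path comes from outside $A(r,R)$, enters the region $\|z\|_\infty<r$, and goes out again. If $O_k$ occurs, the path meets the arch on the way in and on the way out. By (M), its portion between these two sites is $q_k$-open, so $V_k$ occurs. If the part of the path in $A(r,R)$ is also $p$-open, the following event therefore occurs:
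\begin{equation}
G(r)=H_p(r,R)\cap\bigcap_{k=0}^{\ell-1}\big(O_k^c\cup V_k\big).
\end{equation}
It depends only on the labels in $A(r,R)$.

Take $p=p_m^+$ and $R\le\delta m$, where $\delta$ is given by Lemma~\ref{lem:arms} for the ratios $8,8^2,\dots,8^\ell$. We split $G(r)$ according to the first $k$ for which $O_k$ occurs. The events $H_p$ are decreasing in the labels and the events $O_j^c$ are increasing, so they are negatively correlated by Harris' inequality. The case in which no $O_k$ occurs thus contributes at most $C_08^{-\ell}(1-b_\lambda)^\ell$.

If $k$ is the first index, then the four events
\[
H_p(r,r_k)\cap\bigcap_{j<k}O_j^c,\qquad V_k,\qquad O_k,\qquad H_p(r_{k+1},R)
\]
all occur. They depend on disjoint regions. By Harris' inequality and Lemma~\ref{lem:arms}, their joint probability is at most
\[
C_08^{-k}\,\Pb\Big(\bigcap_{j<k}O_j^c\Big)\cdot\eta_\lambda\cdot\Pb(O_k)\cdot C_08^{-(\ell-k-1)}
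=8C_0^2\,\eta_\lambda\,8^{-\ell}\,\Pb(k\text{ is the first index}).
\]
Summing over $k$ gives
\begin{equation}
\Pb(G(r))\le8^{-\ell}\big[C_0(1-b_\lambda)^\ell+8C_0^2\eta_\lambda\big].
\end{equation}
Choose $\lambda$ so that the second term in the bracket is at most $1/8$. Then choose $\ell$ so that the first is at most $1/8$. With $\rho=2\cdot8^\ell$ and $\alpha_0=\log2/\log\rho$, we obtain
\begin{equation}\label{eq:block}
\Pb(G(r))\le\frac1{2\rho}=\rho^{-1-\alpha_0}.
\end{equation}

\noindent\textit{Step 3. The level of the branch:} Let $\eps$ be small. Choose $\theta>0$ with $(1-\theta)(1+\alpha_0)>1$, and put $m=\eps^\theta L$ and $p=p_m^+$. We claim that, with very high probability, the part of the branch from $-L/2$ to $L/2$ lying in $\|z\|_\infty\le L/4$ is $p$-open.

In the bond model, suppose that a bond $e$ of this part is $p$-closed. Removing $e$ splits the tree into two components, one containing each end of the branch. By (M), every bond between the components has label at least $w(e)$. The duals of these bonds form a $p$-closed path that crosses $e$ and separates the two ends. One endpoint of this path lies on the boundary outside $[-L/2,L/2]$, so its diameter is at least $L/5$.

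In the triangular model, suppose that a site $v$ of this part is $p$-closed, and remove a bond of the branch incident to $v$. By (M), every bond between the two components has an endpoint with label at least $w(v)$. Consecutive bonds of this cut belong to a common triangle, so these endpoints again form a $p$-closed path of diameter at least $L/5$.

By (P2), in either model such a path exists with probability at most $C\eps^{-2\theta}\exp(-c\eps^{-\theta})$. This proves the claim.

If the branch is $p$-open in this region and meets $\Disc(0,\eps L)$, then by Step~2 the events $G(2\eps L\rho^j)$ occur for all $j\ge0$ with $2\eps L\rho^{j+1}\le\delta m$. These events are independent, and there are at least $\log_\rho(\eps^{\theta-1})-C$ of them. By~\eqref{eq:block}, the left side of~\eqref{eq:exponent} is at most
\[
C\eps^{(1-\theta)(1+\alpha_0)}+C\eps^{-2\theta}\exp(-c\eps^{-\theta}).
\]
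This proves~\eqref{eq:exponent} with $1+\alpha=(1-\theta)(1+\alpha_0)$, and completes the proof of Theorem~\ref{thm:branch}. \qed

\medskip
The proof uses the shape of $D$ only through a flat piece of its boundary. It applies equally to any smooth Jordan domain whose boundary contains a horizontal segment. In such domains the free uniform spanning tree has a conformally invariant limit~\cite{LSW}, so no subsequential limit of the free MST coincides with it. Table~\ref{tab:summary} collects the results.

\begin{table}[ht]
\centering
\caption{The obstruction to SLE or to conformal invariance found for each object.}\label{tab:summary}
\medskip
\begin{tabular}{@{}llll@{}}
\toprule
Object & Model & Obstruction & Theorem\\
\midrule
NTIP and BFS driving functions & site & unbounded oscillation & \ref{thm:driving}(a)\\
DFS driving function & site & bias at every scale & \ref{thm:driving}(b)\\
Invaded cluster & site & dependence on the target size & \ref{thm:cluster}\\
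Branch of the spanning tree & bond, triangular & boundary exponent above one & \ref{thm:branch}\\
\bottomrule
\end{tabular}
\end{table}

\section{Conclusions}\label{sec:conclusions}

We proved that none of the three explorations of the invasion tree studied in~\cite{Abril} has a Brownian driving function in the scaling limit. For NTIP and BFS, the rescaled driving functions are not even tight. For DFS, the exploration prefers the right side at every scale, and no constant drift accounts for this.

We also showed that the failure is not caused by the choice of exploration. The invaded cluster is not conformally invariant, and neither are the branches of the minimal spanning tree. The latter result compares two bounds on one boundary exponent. Conformal invariance of a spanning tree would make it at most one, while the minimax property makes it larger than one.

Several questions remain open. Theorem~\ref{thm:branch} uses self-duality, and we have not proved it for site labels on the square lattice. It also uses the boundary, so it does not decide whether the whole-plane limit constructed in~\cite{GPS} is invariant under inversion. Finally, we have not determined the value of the boundary exponent, or whether the DFS driving function has a non-Brownian scaling limit.

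\paragraph{Data availability} No data were generated or analyzed for this study.

\end{document}
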